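\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}
\usepackage[letterpaper,margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\title{Optimal Sorting with Forbidden Comparisons Needs Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In 1976, Fredman asked how good the information-theoretic bound for sorting is. Suppose that a directed acyclic graph $G$ records what is known about the order of $n$ elements, and that $e(P_G)$ linear orders are compatible with it. If any two elements may be compared, then the bound is tight: simple deterministic algorithms sort with $O(\log e(P_G))$ comparisons.

In \emph{generalised sorting}, only the edges of a given graph $H$ may be compared, and the sorted order is promised to be a path in $H$. A sequence of randomised algorithms, starting with Huang, Kannan and Khanna ('11) and ending with Daliri and Mackey ('26), has brought the expected cost of this problem down to the optimal $O(n \log n)$.

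We prove that this cannot be achieved deterministically. There is a constant $c>0$ such that, for all large $n$, some graph $H$ forces every deterministic algorithm to make more than $n^{1+c}$ comparisons. So once comparisons can be forbidden, deterministic algorithms miss the information-theoretic bound by a polynomial factor, whereas randomised algorithms attain it in the worst case. The proof is an adversary argument on a blow-up of the Hamming cube.
\end{abstract}

\section{Introduction}

An algorithm that must identify one out of $N$ linear orders needs $\log N$ comparisons. Fredman~\cite{fredman} asked when this many suffice. The question has been studied for two main generalisations of sorting, which we state as one problem.

The input is a ground set $X$ of size $n$, a directed acyclic graph $G$ over $X$, and an undirected graph $H$ over $X$. An oracle $O_L$ holds a linear order $L$ that extends the partial order $P_G$ induced by $G$. We are promised that any two elements that are consecutive in $L$ are adjacent in $H$. A \emph{query} names an edge of $H$, and reveals which endpoint comes first in $L$. The task is to output $L$. The promise guarantees that the answers to all queries determine $L$.

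If $H$ is complete, this is \emph{sorting under partial information}. If $G$ is empty, it is \emph{generalised sorting}, or sorting with forbidden comparisons. In both cases there are at most $e(P_G) \le n!$ candidates for $L$, where $e(P_G)$ counts the linear extensions of $P_G$.

\paragraph{Previous work.}
When $H$ is complete, the counting bound is tight and randomness is not needed. Fredman~\cite[TCS'76]{fredman} uses $\log e(P_G)+O(n)$ queries, and Kahn and Saks~\cite[Order'84]{ks} use $O(\log e(P_G))$. Kahn and Kim~\cite[STOC'92]{kk} and Cardinal, Fiorini, Joret, Jungers and Munro~\cite[STOC'10]{cfjjm} reach the latter bound in polynomial time. Haeupler, Hlad\'ik, Iacono, Rozho\v{n}, Tarjan and T\v{e}tek~\cite[SODA'25]{hhirtt} reach it in optimal time. Van der Hoog, Rotenberg and Rutschmann~\cite[SOSA'25]{hrr} show that insertion sort with finger search suffices for this, and Rutschmann~\cite['26]{rutschmann} makes the preprocessing optimal as well. All of these algorithms are deterministic, and all rely on being able to compare any pair.

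When $H$ is arbitrary, progress has come from randomisation. Huang, Kannan and Khanna~\cite[FOCS'11]{hkk} use $\tilde O(n^{3/2})$ queries. Kuszmaul and Narayanan~\cite[FOCS'21]{kn} use $\tilde O(\sqrt{mn})$ queries if $H$ has $m$ edges. Daliri and Mackey~\cite['26]{dm} report three further bounds from 2026: $O((n\log n)^{4/3})$ by Behnezhad and Ferrante, $O(n\log^4 n)$ by Khanna, Putterman and Song, and the same bound in polynomial time by Mumey. They then obtain $O(n\log n)$ expected queries for every $H$, which is optimal.

Deterministic algorithms are known under additional assumptions. Banerjee and Richards~\cite[SWAT'16]{br} use $O((f+n)\log n)$ queries if only $f$ pairs are forbidden. Lu, Ren, Sun and Zhang~\cite[SOSA'21]{lrsz} assume predicted answers of which $w$ are wrong. They use $O(nw)$ queries deterministically, against $O(n\log n+w)$ with randomness. For the related problem of matching nuts and bolts, Koml\'os, Ma and Szemer\'edi~\cite[SIDMA'98]{kms} remove the randomness at no asymptotic cost. One could therefore hope that the same is possible for every $H$. We know of no earlier lower bound for generalised sorting beyond $\Omega(n\log n)$.

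\paragraph{Contribution.}
We show that randomness cannot be removed.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ with the following property. For every sufficiently large $n$, there are graphs $G$ and $H$ on $n$ elements such that every deterministic algorithm makes more than $n^{1+c}$ queries for some order $L$ that satisfies the promise.
\end{theorem}

The theorem counts only queries, so it allows unlimited computation. It remains true if $G$ is withheld. Together with~\cite{dm}, it separates the deterministic from the randomised complexity of generalised sorting by a polynomial factor. It also shows that the deterministic $O(\log e(P_G))$ bound for directed acyclic graphs has no extension to forbidden comparisons, even up to polylogarithmic factors. Our constant is tiny ($c=2^{-152}$), and we have not tried to optimise it. We leave the correct deterministic exponent open.

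The idea is as follows. The graph $G$ consists of disjoint red and blue paths, called \emph{strands}, and $H$ joins only strands of different colours. By default, the adversary answers that red precedes blue. It cannot do so forever, because $L$ must be a path in $H$. It has to move a few blue strands to the front and cut them up, to serve as connectors between red strands. Likewise, it has to move a few red strands to the back.

Before a blue strand can be moved, all red strands that were compared with it must be placed. This is a loss for the adversary: when the algorithm makes many more than $n$ queries, a strand has more such obstacles than it has elements. We construct $H$ so that large groups of blue strands share their obstacles. The groups are faces of a Hamming cube. Whichever queries were made, some face is cheap to unlock, and that face is still adjacent to nearly all red strands. The adversary unlocks a fresh face whenever the algorithm has learned too much about the previous one.

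Three of our tools are standard. These are concentration on the cube~\cite{mcdiarmid}, the removal of a maximal non-expanding set as in non-blocking networks~\cite{ffp}, and greedy online matching in logarithmically many layers~\cite{mrs}.

\section{Adversary}

Logarithms are base $2$. Let $k$ be a sufficiently large multiple of $200$, and put
\[
\lambda = 2^{k/20},\qquad R = 2^{74}k,\qquad D = 2^{144}k,\qquad V=\{0,1\}^D,\qquad K = 2^{5D},\qquad M = K|V|.
\]
The remaining parameters are
\[
\tau=\lambda^5,\quad \ell=\lambda^{24},\quad s=\frac{|V|}{\lambda^{20}},\quad z=\frac{|V|}{\lambda^{50}},\quad q=\frac{M}{\lambda^{6}},\quad h=\frac{M}{\lambda^{18}},\quad T=\lambda^4M.
\]
Note that $|V|$ exceeds every power of $\lambda$ that we use, and that $D=O(\log\lambda)$.

\paragraph{The instance.}
We call the points of $V$ \emph{cells}. Two cells are \emph{near} if their Hamming distance is at most $R$, so every cell is near itself. For $Z\subseteq V$, let $\Gamma(Z)$ be the set of cells that are near some cell of $Z$.

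Every cell contains $K$ red and $K$ blue \emph{strands}. A strand is a directed path on $\lambda^3$ elements, and $G$ is the disjoint union of all strands. The graph $H$ contains the edges of $G$. It also contains all edges between a red strand and a blue strand whenever their cells are near. There are $n=2\lambda^3M$ elements. We show that $T=\lambda n/2$ queries do not suffice.

\paragraph{Faces.}
Let $I$ be a set of $k$ coordinates and let $y$ be a cell. The \emph{face} $S(I,y)$ consists of the $s$ cells that agree with $y$ on $I$. Its \emph{halo} $W(I,y)$ consists of the cells that disagree with $y$ in at most $k/200$ coordinates of $I$. The halo depends only on the face. The next two lemmas are all we need to know about the cube. We prove them in Section~\ref{sec:cube}.

\begin{lemma}\label{lem:cube}
Let $Z\subseteq V$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $|Z|>z$, then $\Gamma(Z)$ contains all but a $\lambda^{-50}$ fraction of $V$, and of every face.
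\item If $|Z|\le z$, then $|\Gamma(Z)|\ge \ell|Z|$.
\item Every halo has at most $\lambda s$ cells. If $x$ is near $y$, and $I$ is a uniformly random set of $k$ coordinates, then $\Pr[x\notin W(I,y)]\le\lambda^{-6}$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Pruning]\label{lem:prune}
Let $B\subseteq V$ contain at least half of $V$, or at least half of some face. For every $A\subseteq V$ there is a set $Z\subseteq A$ with $|Z|\le z$ and $|\Gamma(Z)\cap B|\le\ell|Z|$, such that
\[
|\Gamma(Z')\cap (B\setminus\Gamma(Z))|\ge \ell|Z'|\qquad\text{for all } Z'\subseteq A\setminus Z \text{ with } |Z'|\le z .
\]
\end{lemma}

\paragraph{Data structures.}
The adversary builds $L$ from both ends. The \emph{lower list} is a sequence of strands that alternates in colour and starts with a red strand. Consecutive strands lie in near cells. Its blue strands are called \emph{hosts}. Each of the $\lambda^3-1$ gaps between consecutive elements of a host is a \emph{slot}. A slot may hold one entire red strand, from a cell near the cell of the host. Strands in slots also count as part of the list. Reading out the elements of the lower list gives a path in $H$. Except in the middle of a procedure, the list ends with a red strand, whose cell we call its \emph{end cell}.

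The \emph{upper list} is the mirror image, obtained by exchanging the colours and reversing the order. It grows downwards, its hosts are red, and its slots hold blue strands. The instance has the same symmetry. We state everything for the lower list, and the mirrored statement is always implied.

A strand that is in neither list is \emph{free}. The \emph{current order} consists of the lower list, the free red strands, the free blue strands and the upper list, in this sequence. Within a strand it follows $G$. The adversary answers every query according to the current order. If a query involves two different strands that are both free, it records this as an edge in a graph $F$ on the strands. It only makes the following moves.
\begin{enumerate}[label=(M\arabic*),noitemsep]
\item Append a free blue strand to the lower list, provided that all its $F$-neighbours are in the lower list.
\item Append a free red strand $r$ to the lower list, or put it in a slot. The new position must come after every host that was queried against $r$ while being in the lower list.
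\end{enumerate}

\begin{lemma}\label{lem:consistent}
These moves never change the current order of a queried pair. Moreover, every $F$-neighbour of a free blue strand is free or in the lower list.
\end{lemma}

\begin{proof}
Apart from strands of its own colour, to which it has no edges, a blue strand moved by (M1) only overtakes free red strands. If one of them had been queried against it, then both were free at the time, so they would be $F$-neighbours. This is excluded.

The only blue elements that a red strand $r$ overtakes in (M2) belong to hosts in the lower list. Suppose that such a host was queried against $r$. If it was free at the time, then by (M1) it could not have entered the list before $r$. If it was already in the list, then (M2) puts $r$ after it.

Finally, a red strand enters the upper list only after all its $F$-neighbours have, and it gains no $F$-edges afterwards.
\end{proof}

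\paragraph{Phases and marks.}
The adversary works in \emph{phases}. It uses the following terms.
\begin{itemize}[noitemsep]
\item A strand is \emph{heavy} if its degree in $F$ is at least $\tau$, and \emph{light} otherwise.
\item A red strand is \emph{delayed} if, in the present phase, a query between it and a host of the lower list was answered while it was free. For blue strands this is mirrored.
\item A strand is \emph{spoiled} if it has a delayed $F$-neighbour.
\item A strand is \emph{bad} if it is heavy or spoiled. It is \emph{clean} if it is free and not bad.
\end{itemize}
Initially all cells are \emph{live}. Some will be declared \emph{dead}, and some will be marked as \emph{spent}. Both are permanent. A cell is \emph{eligible} if it is live, is not spent, and contains at most $K/4$ bad strands. The adversary keeps a set $C$ of eligible cells, the \emph{core}, from which it draws clean strands. It maintains two invariants.
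\begin{enumerate}[label=(I\arabic*),noitemsep]
\item All free strands lie in live cells, and both end cells are live.
\item Every set $Z$ of at most $z$ live cells satisfies $|\Gamma(Z)\cap C|\ge\ell|Z|$.
\end{enumerate}

In each phase, each list has a \emph{stock}. This is a set of hosts that were appended after the last query of the preceding phases. It comes with a set $S'$ of cells and a set $E$ of \emph{exceptional} cells. The stock has $K/8$ \emph{main hosts} from every cell of $S'$. For every $x\in E$ it also has $K$ \emph{private hosts} from cells near $x$. It satisfies
\begin{equation}\label{eq:stock}
|\Gamma(Z)\cap S'|\ge\min\{|Z|,\,s/4\}\qquad\text{for every set $Z$ of live cells outside $E$.}
\end{equation}
A free red strand that is not delayed may be put in a slot of the stock by (M2). Indeed, any query between it and a host belongs to an earlier phase, so that host precedes the stock.

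\paragraph{Procedures.}
The adversary uses six procedures. We show in Section~\ref{sec:proof} that all their steps can be carried out.

\medskip\noindent
\textsc{Insert}$(r)$. Here $r$ is a free red strand that is not delayed. If its cell is in $E$, put $r$ in an empty slot of a private host of that cell. Otherwise use the main hosts. Their slots are divided into $J=6D+1$ \emph{layers}, with $\lfloor(\lambda^3-1)/J\rfloor$ slots per host in each layer. Put $r$ in an empty slot of a main host from a near cell, using the first layer that has one.

\medskip\noindent
\textsc{Host}$(b)$. Here $b$ is a clean blue strand from a cell near the end cell. \textsc{Insert} every free $F$-neighbour of $b$. There are fewer than $\tau$ of them, and none is delayed. Then append $b$, which is allowed by Lemma~\ref{lem:consistent} and (M1).

\medskip\noindent
\textsc{Travel}$(y)$. Here $y\in C$. Take a sequence of at most $|V|$ core cells that ends in $y$, in which the first is near the end cell and consecutive ones are near each other. For each of them, \textsc{Host} a clean blue strand of that cell, and then append a clean red strand of that cell.

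\medskip\noindent
\textsc{Supply}$(Z)$. Here $Z$ is a set of at most $z$ live cells. By (I2) and Hall's theorem, assign to each $x\in Z$ a set of $\ell$ core cells near $x$, using no core cell twice. In each assigned cell select $K/\ell$ clean blue strands, in the way specified in Lemma~\ref{lem:minor}. For each assigned cell, \textsc{Travel} there without using selected strands. Then alternately \textsc{Host} a selected strand and append a clean red strand of that cell. Each $x\in Z$ thereby obtains $K$ new private hosts.

\medskip\noindent
\textsc{Retire}$(Y)$. This removes a set $Y$ of cells from the core. Apply Lemma~\ref{lem:prune} with $B=C\setminus Y$ and with $A$ the set of live cells. Let $Z$ be the result and put $C'=B\setminus\Gamma(Z)$. If $Z\neq\emptyset$, then for each of the two lists call \textsc{Supply}$(Z)$ and \textsc{Travel} to a cell of $C'$. After this, put all free strands in cells of $Z$ in slots of the new private hosts, and declare $Z$ dead. Finally, set $C\gets C'$.

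\medskip\noindent
\textsc{Restock}. This builds the stock of the next phase. Until that phase starts, \textsc{Insert} keeps using the old stock.
\begin{enumerate}[noitemsep]
\item Choose a face $S$ with fixed coordinates $I$ and halo $W$. For $y\in S$, let $\bar y$ be $y$ with all coordinates in $I$ flipped. Then $\bar y$ is near $y$, and $\bar y\notin W$. Call a strand \emph{suitable} if it is clean and blue, and all its $F$-neighbours lie in cells of $W$. Call $y\in S$ \emph{fine} if $y,\bar y\in C$ and $y$ contains at least $K/4$ suitable strands. The face is chosen so that at least $3s/4$ of its cells are fine.
\item Call \textsc{Retire} on $W\cup\{\bar y: y\in S\}$, and then mark these cells as spent.
\item Let $S'$ be the set of cells $y$ that were fine in Step~1 and for which $y$ and $\bar y$ are still live. For each $y\in S'$, \textsc{Travel} to a core cell near $y$. Then, $K/8$ times, \textsc{Host} a suitable strand of $y$ and append a free red strand of $\bar y$. These are the new main hosts.
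\item Apply Lemma~\ref{lem:prune} with $B=S'$ and with $A$ the set of live cells. Let $E$ be the result. Call \textsc{Supply}$(E)$ to obtain the new private hosts.
\end{enumerate}

Algorithm~\ref{algo:adversary} puts these together. Initially each list consists of one arbitrary strand of the right colour, and $C=V$. So (I2) holds by Lemma~\ref{lem:cube}(b). The first phase has no queries and consists only of a call to \textsc{NextPhase}. It needs no stock, because $F$ is empty.

\begin{algorithm}[h]
\caption{The adversary}\label{algo:adversary}
\begin{algorithmic}[1]
\Procedure{Answer}{a query}
\If{it involves a host and a free strand $r$ that is heavy and not delayed}
\State \textsc{Insert}$(r)$ into the list of that host \Comment{a \emph{forced} insertion}
\EndIf
\State Answer according to the current order, and update $F$ and the marks
\State \textsc{Retire}(the core cells that now contain more than $K/4$ bad strands)
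\If{this phase has had $q$ queries or $h$ forced insertions}
\State \textsc{NextPhase}
\EndIf
\EndProcedure
\Procedure{NextPhase}{}
\State \textsc{Restock} the lower list, and then the upper list
\State Switch to the new stocks \Comment{no strand is delayed or spoiled any more}
\State $C\gets$ all eligible cells \Comment{$C$ can only grow, so (I2) is kept}
\EndProcedure
\end{algorithmic}
\end{algorithm}

\subsection{Proof of the lower bound}\label{sec:proof}

We consider a run with at most $T$ queries, followed by at most $\lambda^{18}$ further calls to \textsc{NextPhase}. The five lemmas below are proved together, by induction over the steps of the run. That is, each proof may assume that all earlier steps succeeded.

\begin{lemma}\label{lem:counts}
At any time there are at most $3M/\lambda$ bad strands. A single query makes at most $2\tau$ strands bad. The number of phases is at most $\Phi:=2\lambda^{18}$.
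\end{lemma}

\begin{proof}
The graph $F$ has at most $T$ edges, so at most $2T/\tau=2M/\lambda$ strands are heavy. Because of the forced insertions, a strand is light at the moment when it becomes delayed. A query that delays a strand therefore spoils fewer than $\tau$ strands. A query that adds an edge to $F$ affects only its two strands. Hence at most $\tau q=M/\lambda$ strands are spoiled in a phase.

At most $T/q=\lambda^{10}$ phases have $q$ queries. Only heavy strands are inserted by force, so at most $(2M/\lambda)/h=2\lambda^{17}$ phases have $h$ forced insertions. There are at most $\lambda^{18}+2$ other phases.
\end{proof}

\begin{lemma}\label{lem:core}
Invariants (I1) and (I2) are maintained, and at most $z$ cells die in each phase. At all times $|C|\ge(1-O(1/\lambda))|V|$. Every live cell is near a core cell, and $C$ is connected under nearness.
\end{lemma}

\begin{proof}
Consider a call to \textsc{Retire}. By induction, at most $z$ cells died earlier in this phase, and this call adds at most $z$. A cell outside $B$, or outside $C'$, is of one of four kinds.
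\begin{itemize}[noitemsep]
\item It is dead or about to die. There are at most $(\Phi+1)z$ such cells.
\item It is spent or about to be. There are at most $2\Phi(\lambda+1)s$ such cells, by Lemma~\ref{lem:cube}(c).
\item It contains more than $K/4$ bad strands. There are at most $12|V|/\lambda$ such cells, by Lemma~\ref{lem:counts}.
\item It was removed in this phase as a member of some $\Gamma(Z)\cap B$. There are at most $2\ell z$ such cells.
\end{itemize}
Each count is $O(|V|/\lambda)$. So Lemma~\ref{lem:prune} applies, and it gives (I2) for $C'$ and the cells that stay live. Since $Z\subseteq\Gamma(Z)$, the cells of $C'$ stay live.

Each cell of $Z$ has $K$ new private hosts in each list, which is enough for all its free strands. These hosts were appended after the most recent query, so (M2) allows us to use their slots. Both end cells were moved to $C'$. This gives (I1). The other procedures only move end cells to live cells.

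Within a phase the core only shrinks. So no cell that died in this phase is near a cell of $C'$. By Lemma~\ref{lem:cube}(a), there are at most $z$ such cells.

Invariant (I2) for a single cell shows that every live cell is near a core cell. A component $Q$ of $C$ has $\Gamma(Q)\cap C=Q$, so $|Q|>z$ by (I2). By Lemma~\ref{lem:cube}(a), $Q$ then contains all but $z$ cells of $C$. There can be only one such component.
\end{proof}

In particular, the routes needed by \textsc{Travel} exist. We must also make sure that the core does not run out of clean strands. We say that a strand is \emph{consumed} if it is appended or inserted during a call to \textsc{Travel} or \textsc{Supply}.

\begin{lemma}\label{lem:minor}
The selections in \textsc{Supply} can be made so that, over the whole run, at most $K/16$ light strands of each cell are consumed. Every core cell always contains at least $K/2$ clean strands of each colour.
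\end{lemma}

\begin{proof}
We first specify the selection. Consider a call to \textsc{Supply}. For a cell $x$, let $e_x$ be the number of $F$-edges between light free red strands of $x$ and clean blue strands of assigned cells. Pick each clean blue strand of each assigned cell independently with probability $p=4/\ell$. An assigned cell has at least $K/2$ such strands. So it gets fewer than $K/\ell$ picks with probability at most $\exp(-K/(4\ell))$.

Let $\xi_x$ be the number of the $e_x$ edges whose blue end is picked. It has mean $pe_x$, and it is a sum of independent variables with values in $[0,\tau]$. Hence $\mathbb{E}\exp(\xi_x/\tau)\le\exp(2pe_x/\tau)$, and so
\[
\Pr[\xi_x\ge 2pe_x+2D\tau]\le \exp(-2D).
\]
By a union bound over the $2^D$ cells, some outcome avoids all these events. Fix it, and select $K/\ell$ of the picked strands in each assigned cell. Hosting them inserts at most $2pe_x+2D\tau$ light strands of $x$.

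We now add up over the run. For each list, a cell is assigned at most twice per phase. It is assigned at most once in Step~4 of \textsc{Restock}. It is assigned at most once in \textsc{Retire}, because it then lies in $\Gamma(Z)$ and leaves the core for the rest of the phase. A light strand has fewer than $\tau$ neighbours in $F$. So, for each list and each phase, the numbers $e_x$ of a fixed cell $x$ sum to at most $2\tau K$.

Every call to \textsc{Retire} with $Z\ne\emptyset$ kills a cell. So at most $2|V|+2\Phi\le4|V|$ calls to \textsc{Supply} have a non-empty argument. Outside \textsc{Travel}, the number of light strands of $x$ that are consumed is therefore at most
\[
\underbrace{4\Phi\cdot 2K/\ell}_{\text{appended}}\;+\;\underbrace{2\Phi\cdot 2p\cdot 2\tau K+4|V|\cdot 2D\tau}_{\text{inserted}}\;=\;O(K/\lambda).
\]
There are at most $8|V|^2$ calls to \textsc{Travel}. Each consumes at most $(\tau+1)|V|\le|V|^2$ strands. As $K=|V|^5$, they consume at most $K/\lambda$ strands in total. This proves the first claim.

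A core cell has at most $K/4+2\tau$ bad strands, including while it is being retired. Its other strands can only leave the free set by being consumed. Indeed, forced insertions concern heavy strands. Outside \textsc{Travel}, Step~3 of \textsc{Restock} touches only spent cells. Emptying a cell in \textsc{Retire} is the last action before that cell dies. So at least $K-K/4-2\tau-K/16\ge K/2$ strands of each colour are clean.
\end{proof}

The next lemma is the heart of the argument. It shows that light strands cannot have been queried in a way that obstructs every face.

\begin{lemma}\label{lem:restock}
\textsc{Restock} can be carried out, and the new stock satisfies~\eqref{eq:stock}.
\end{lemma}

\begin{proof}
Choose $I$ and $y\in V$ independently and uniformly at random, and let $S=S(I,y)$. Given $S$, the cell $y$ is uniform in $S$. By Lemma~\ref{lem:core}, both $y$ and $\bar y$ lie in $C$ with probability $1-O(1/\lambda)$.

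Fix $y\in C$ and a clean blue strand of $y$. It has fewer than $\tau$ neighbours in $F$, all in cells near $y$. By Lemma~\ref{lem:cube}(c), it is unsuitable with probability at most $\tau\lambda^{-6}=1/\lambda$. By Markov's inequality, with probability at least $1-4/\lambda$, at most $K/4$ of the clean blue strands of $y$ are unsuitable. In that case at least $K/4$ are suitable. So $y$ is fine with probability $1-O(1/\lambda)$, and some face has at least $3s/4$ fine cells.

At most $z$ cells die in Step~2, so $|S'|\ge3s/4-z\ge s/2$. For $y\in S'$, at most $K/16$ of the suitable strands are consumed, which leaves at least $K/8$. In Step~1 the cell $\bar y$ had at least $K/2$ clean red strands. None of them is an $F$-neighbour of a suitable strand, because $\bar y\notin W$. At most $K/16$ of them are consumed. So Step~3 succeeds.

Finally, let $Z$ be a set of live cells outside $E$. If $|Z|\le z$, then $|\Gamma(Z)\cap S'|\ge|Z|$ by Lemma~\ref{lem:prune}. If $|Z|>z$, then $|\Gamma(Z)\cap S'|\ge s/2-\lambda^{-50}s\ge s/4$ by Lemma~\ref{lem:cube}(a).
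\end{proof}

\begin{lemma}\label{lem:insert}
The first $3h$ calls to \textsc{Insert} on a stock succeed. During its phase, a stock receives at most $2h$ calls.
\end{lemma}

\begin{proof}
An exceptional cell has a private host for each of its red strands. So we only consider the other cells. Every cell of $S'$ offers
\[
\sigma=(K/8)\lfloor(\lambda^3-1)/J\rfloor\ge16K\lambda^2
\]
slots in each layer. Let $u_j$ be the number of calls that find no slot in the layers before layer $j$. The $u_{j+1}$ strands that find no slot in layer $j$ either come from a set $Z$ of at least $u_{j+1}/K$ cells. Layer $j$ is full in every cell of $\Gamma(Z)\cap S'$. By~\eqref{eq:stock},
\[
u_j\ \ge\ \sigma\cdot\min\{u_{j+1}/K,\ s/4\}.
\]
We have $u_j\le3h$ and $\sigma s/4\ge4h$. So the minimum is attained by the first term, and $u_{j+1}\le u_j/2$. Hence $u_{J+1}\le M/2^J<1$, and no call fails.

We now count the calls in one phase. There are at most $h$ forced insertions. Hosting the new main hosts inserts only red strands from the halo. There are at most $K\lambda s=h/\lambda$ of those, \emph{however many $F$-edges lead to them}. The arguments of \textsc{Supply} contain at most $2z$ cells in total, by Lemma~\ref{lem:core}. Hosting the selected strands thus causes at most $2zK\tau=2M/\lambda^{45}$ insertions. \textsc{Travel} causes at most $K/\lambda$. The sum is at most $2h$.
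\end{proof}

It remains to complete the two lists to a linear order.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let a deterministic algorithm play against the adversary, and suppose that it stops after at most $T$ queries. We exhibit two different orders that satisfy the promise and agree with all answers.

Call \textsc{NextPhase} $\lambda^{18}$ times. Each list now has $\lambda^{18}$ stocks that were appended after the last query. By (M2), any free red strand may be put in a slot of any such stock of the lower list. Next, let both lists \textsc{Travel} to the same core cell. The lower list then ends with a red strand of this cell, and the upper list begins with a blue strand of this cell. These two strands are joined in $H$.

At most $M=\lambda^{18}h$ red strands are still free. They lie in cells that have been live throughout. \textsc{Insert} at most $h$ of them into each of the $\lambda^{18}$ stocks, which succeeds by Lemma~\ref{lem:insert}. Do the same for the blue strands and the upper list. Now no strand is free. The lower list followed by the upper list is a Hamiltonian path of $H$ that extends $P_G$. By Lemma~\ref{lem:consistent}, it agrees with all answers.

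Before these last insertions, some core cell contained two free red strands, by Lemma~\ref{lem:minor}. Exchanging their slots is also allowed by (M2), and it gives a second order with the same properties. The algorithm outputs the same order for both, so it is wrong for one of them. A correct algorithm therefore makes more than $T=\lambda n/2$ queries on some input.

We have $\log n=6D+3k/20+1\le 2^{151}\cdot k/20$, so $T\ge\frac12 n^{1+2^{-151}}$. This covers the values of $n$ that arise from some $k$. Consecutive such values differ by a constant factor. For any other $n$, take the largest smaller instance and lengthen one strand, which affects none of the arguments. The theorem follows with $c=2^{-152}$.
\end{proof}

The theorem also limits how little randomness suffices. Suppose that an algorithm is always correct, uses $b$ random bits, and makes $O(n\log n)$ queries in expectation. Running it with all $2^b$ seeds in turn, one query at a time, is a deterministic algorithm with $O(2^b\, n\log n)$ queries. Hence $b=\Omega(\log n)$.

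\section{Deriving Lemmas~\ref{lem:cube} and~\ref{lem:prune} from the bounded differences inequality}\label{sec:cube}

We use the following standard fact~\cite{mcdiarmid}. Let $f\colon\{0,1\}^d\to\mathbb{R}$ change by at most $1$ when one coordinate changes. Then, under the uniform distribution, $\mathbb{E}\exp(\theta(f-\mathbb{E}f))\le\exp(\theta^2d/8)$ for all real $\theta$.

\begin{proof}[Proof of Lemma~\ref{lem:cube}]
(a) Let $1\le d\le D$. Suppose that two non-empty subsets of $\{0,1\}^d$ have densities $\alpha$ and $\beta$, and are at distance at least $R/2$. Let $f$ be the distance to the first set, and let $\theta=R/D$. Then
\[
\alpha\cdot\beta\exp(\theta R/2)\ \le\ \mathbb{E}\exp(-\theta f)\cdot\mathbb{E}\exp(\theta f)\ \le\ \exp(\theta^2D/4).
\]
It follows that $\alpha\beta\le\exp(-R^2/(4D))=\exp(-4k)<2^{-5k}=\lambda^{-100}$. So if $\alpha>\lambda^{-50}$, then $\beta<\lambda^{-50}$.

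For the claim about $V$, apply this to $Z$ and $V\setminus\Gamma(Z)$. For a face $S$, project $Z$ onto $S$ by overwriting the $k$ fixed coordinates. The projection has more than $z/2^k=\lambda^{-50}s$ cells. Every cell of $S\setminus\Gamma(Z)$ is at distance more than $R-k\ge R/2$ from it. Now apply the same bound inside $S$.

(b) Let $Z\neq\emptyset$ and $t=\lceil2z/|Z|\rceil$, so that $2z\le t|Z|\le3z$. The union $U$ of $t$ independent uniformly random translates of $Z$ has expected size
\[
|V|\bigl(1-(1-|Z|/|V|)^t\bigr)\ \ge\ \tfrac34\,t|Z|\ >\ z.
\]
Fix an outcome with $|U|>z$. By part (a), $t|\Gamma(Z)|\ge|\Gamma(U)|\ge|V|/2$. Therefore $|\Gamma(Z)|\ge\lambda^{50}|Z|/6\ge\ell|Z|$.

(c) The binary entropy of $1/200$ is less than $1/20$. Hence $\sum_{i\le k/200}\binom{k}{i}\le2^{k/20}=\lambda$, which bounds the size of a halo by $\lambda s$. If $x\notin W(I,y)$, then at least $k/200$ of the coordinates in $I$ are among the at most $R$ coordinates where $x$ and $y$ differ. This has probability at most
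\[
\binom{k}{k/200}\Bigl(\frac RD\Bigr)^{k/200}\ \le\ \lambda\cdot2^{-70k/200}\ =\ \lambda^{-6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prune}]
Consider the sets $Z\subseteq A$ with $|Z|\le2z$ and $|\Gamma(Z)\cap B|\le\ell|Z|$. The empty set is one of them. Let $Z$ be maximal under inclusion. If $|Z|>z$, then Lemma~\ref{lem:cube}(a) gives $|\Gamma(Z)\cap B|\ge s/4>2\ell z$, a contradiction. So $|Z|\le z$.

Let $Z'\subseteq A\setminus Z$ be non-empty with $|Z'|\le z$. Then $|Z\cup Z'|\le2z$, so maximality gives $|\Gamma(Z\cup Z')\cap B|>\ell|Z|+\ell|Z'|$. At most $\ell|Z|$ of these cells lie in $\Gamma(Z)$. The others lie in $\Gamma(Z')\cap(B\setminus\Gamma(Z))$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{br} I.~Banerjee and D.~Richards. Sorting under forbidden comparisons. In \emph{SWAT}, 2016.
\bibitem{cfjjm} J.~Cardinal, S.~Fiorini, G.~Joret, R.~M. Jungers, and J.~I. Munro. Sorting under partial information (without the ellipsoid algorithm). \emph{Combinatorica}, 2013. Preliminary version in \emph{STOC}, 2010.
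\bibitem{dm} M.~Daliri and L.~Mackey. Optimal generalized sorting. arXiv:2612.06291, 2026.
\bibitem{ffp} P.~Feldman, J.~Friedman, and N.~Pippenger. Wide-sense nonblocking networks. \emph{SIAM Journal on Discrete Mathematics}, 1988.
\bibitem{fredman} M.~L. Fredman. How good is the information theory bound in sorting? \emph{Theoretical Computer Science}, 1976.
\bibitem{hhirtt} B.~Haeupler, R.~Hlad\'ik, J.~Iacono, V.~Rozho\v{n}, R.~E. Tarjan, and J.~T\v{e}tek. Fast and simple sorting using partial information. In \emph{SODA}, 2025.
\bibitem{hrr} I.~van der Hoog, E.~Rotenberg, and D.~Rutschmann. Simpler optimal sorting from a directed acyclic graph. In \emph{SOSA}, 2025.
\bibitem{hkk} Z.~Huang, S.~Kannan, and S.~Khanna. Algorithms for the generalized sorting problem. In \emph{FOCS}, 2011.
\bibitem{kk} J.~Kahn and J.~H. Kim. Entropy and sorting. In \emph{STOC}, 1992.
\bibitem{ks} J.~Kahn and M.~Saks. Balancing poset extensions. \emph{Order}, 1984.
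\bibitem{kms} J.~Koml\'os, Y.~Ma, and E.~Szemer\'edi. Matching nuts and bolts in $O(n\log n)$ time. \emph{SIAM Journal on Discrete Mathematics}, 1998.
\bibitem{kn} W.~Kuszmaul and S.~Narayanan. Stochastic and worst-case generalized sorting revisited. In \emph{FOCS}, 2021.
\bibitem{lrsz} P.~Lu, X.~Ren, E.~Sun, and Y.~Zhang. Generalized sorting with predictions. In \emph{SOSA}, 2021.
\bibitem{mcdiarmid} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}, 1989.
\bibitem{mrs} D.~Musatov, A.~Romashchenko, and A.~Shen. Variations on Muchnik's conditional complexity theorem. \emph{Theory of Computing Systems}, 2011.
\bibitem{rutschmann} D.~Rutschmann. Sorting under partial information with optimal preprocessing time via unified bound heaps. arXiv:2604.12653, 2026.
\end{thebibliography}

\end{document}
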